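# Berger's conjecture on the area of small disks, and its non-reversible Finsler counterpart

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Riemannian disk without conjugate points, containing a point at distance $R$ from its boundary, has area at least $8R^2/\pi$. Equality holds only for the round hemisphere. This settles the two-dimensional case of Berger's conjecture on balls of radius at most half the injectivity radius. We also extend the Cossarini–Sabourau inequality for Finsler disks to non-reversible metrics, with optimal constants.

## 1. Introduction

### Previous results

Let $\Sigma$ be a complete Riemannian surface. Berger's conjecture (see [CK, §6], [CCLW], [CS]) asserts that
$$
\operatorname{area}B(p,R)\ \ge\ \frac8\pi R^2\qquad\text{whenever } R\le \tfrac12\operatorname{inj}(\Sigma),\tag{1}
$$
with equality only for the round hemisphere of intrinsic radius $R$. To our knowledge, the best previous results are the following.

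* Non-sharp bounds were proved by Berger [B] and Croke [C1]. The best constant, due to Croke [C3], is $(8-\pi)/2=2.429\ldots$, whereas $8/\pi=2.546\ldots$.
* On a closed surface, (1) holds on average over $p$ (Croke [C2]).
* Chambers, Croke, Liokumovich and Wen [CCLW] proved (1) when $R$ is at most half the *convexity* radius. This hypothesis excludes the hemisphere.
* Cossarini and Sabourau [CS] proved that a *reversible* Finsler disk of radius $R$ whose interior geodesics are minimizing has Holmes–Thompson area at least $6R^2/\pi$. They showed that $6/\pi$ is optimal in that class.
* For non-reversible Finsler metrics, the Croke-type inequalities of [YZ] have constants depending on the uniformity constant of the metric.

### New results

All disks are compact with smooth boundary. All metrics are smooth, and Finsler metrics are strongly convex.

Our first theorem raises the constant of [CS] to its optimal value for Riemannian metrics. It also weakens the hypothesis of minimizing geodesics to the absence of conjugate points.

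**Theorem A.** *Let $(D,g)$ be a Riemannian disk such that no geodesic segment in its interior contains a pair of conjugate points. Let $O$ be an interior point and $R=d(O,\partial D)$. Then*
$$\operatorname{area}(D)\ge\frac8\pi R^2 .$$
*Equality holds if and only if $D$ is a round hemisphere with pole $O$.*

The proof gives an explicit remainder term; see (7).

**Corollary.** *Berger's conjecture holds for surfaces, including the equality case. Moreover, if $R\le\frac12\operatorname{inj}(\Sigma)$, the first nonzero Neumann eigenvalue of $B(p,R)$ is at most $\pi^2/(2R^2)$, with equality only for the hemisphere.*

The eigenvalue bound was conjectured by Croke [C3], who showed that it would follow from (1).

Our second theorem removes the reversibility assumption from [CS]. The Holmes–Thompson area is $1/\pi$ times the symplectic volume of the unit co-disk bundle. A geodesic is *reversible* if, traversed backwards, it is again a geodesic up to parametrization.

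**Theorem B.** *Let $(D,F)$ be a Finsler disk, not necessarily reversible, whose interior geodesics are minimizing. For an interior point $O$, put*
$$R=\tfrac12\min_{x\in\partial D}\big(d(O,x)+d(x,O)\big),\qquad T=\min_{x\in\partial D}d(O,x).$$

*(a) The Holmes–Thompson area satisfies*
$$\operatorname{area}(D)>\frac4\pi R^2\qquad\text{and}\qquad \operatorname{area}(D)>\frac1\pi T^2 .$$
*Both constants are optimal, even among forward metric balls centered at $O$.*

*(b) If the interior geodesics through $O$ are reversible, then $\operatorname{area}(D)>\frac6\pi R^2$.*

Part (b) contains the inequality of [CS], with a different and short proof, and shows that it is strict. Its constant is optimal by the examples of [CS].

### Methods and credit

Theorem A combines the conformal method of Loewner and Pu with integration of the index form over the unit tangent bundle, in the tradition of Hopf [Ho], Berger and Green [G]. Bangert and Emmerich [BE] applied Hopf's method to asymptotic area growth. The new ingredient is the test function (4), which depends on the direction as well as the point.

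The strategy for Theorem B(b), a reverse isoperimetric inequality followed by a differential inequality, follows Croke's Riemannian argument [C3]. As in [CS], we encode geodesics by boundary intervals and count crossings. Our examples describe a Finsler metric by a family of distance-like functions, as in Ivanov's work [I].

## 2. Proof of Theorem A

### 2.1. The integrated index form

Let $X$ be the geodesic vector field on the unit tangent bundle $SD$, let $d\mathcal L$ be the Liouville measure, and let $K$ be the Gauss curvature.

**Lemma 1.** *If $f$ is a Lipschitz function on $SD$ vanishing over $\partial D$, then*
$$I(f):=\int_{SD}\big((Xf)^2-Kf^2\big)\,d\mathcal L\ \ge\ 0 .$$

*Proof.* By density in $H^1_0$, we may assume that $f$ is smooth with compact support over the interior of $D$. Embed $D$ isometrically in a closed surface with geodesic flow $\Phi_\tau$, and extend $f$ by zero. Take $\chi\in C_c^\infty(\mathbb R)$ with $\int\chi^2=1$.

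For each unit vector $z$, the function $y(\tau)=\chi(\tau)f(\Phi_\tau z)$ is supported in finitely many compact intervals during which the geodesic $\gamma_z$ lies in the interior of $D$. These segments have no conjugate points, so
$$\int\big(y'^2-K(\gamma_z)\,y^2\big)\,d\tau\ge0 .$$
Integrate over $z$. Since $d\mathcal L$ is invariant and $\int\chi\chi'=0$, we obtain
$$I(f)+\int\chi'^2\,d\tau\int f^2\,d\mathcal L\ge0 .$$
Dilating $\chi$ makes $\int\chi'^2$ arbitrarily small. ∎

### 2.2. Conformal coordinates and the test function

Let $H$ be the closed unit hemisphere, with metric
$$g_0=dr^2+\sin^2r\,d\theta^2,\qquad 0\le r\le\pi/2,$$
and area element $dA_0$. By the uniformization theorem, with regularity up to a smooth boundary, we may assume that
$$(D,g)=(H,e^{2u}g_0),\qquad u\in C^\infty(H),$$
and that $O$ is the pole. Below, $\nabla$, $\Delta$ and norms refer to $g_0$.

Write a $g_0$-unit vector and its rotation by $\pi/2$ as
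$$v=\cos\psi\,e_1+\sin\psi\,e_2,\qquad v^\perp=-\sin\psi\,e_1+\cos\psi\,e_2,$$
where $e_1=\partial_r$ and $e_2=\partial_\theta/\sin r$. Identify the two unit tangent bundles by $v\mapsto e^{-u}v$.

A $g$-geodesic with direction $v$ has $g_0$-geodesic curvature $du(v^\perp)$. Thus, if $X_0$ is the geodesic field of $g_0$,
$$X=e^{-u}\big(X_0+du(v^\perp)\,\partial_\psi\big),\qquad K=e^{-2u}(1-\Delta u),\qquad d\mathcal L=e^{2u}\,dA_0\,d\psi .$$
Write $\langle\,\cdot\,\rangle=\int_0^{2\pi}\cdot\;d\psi$ for the unnormalized fiber integral. Then
$$I(f)=\int_H\Big\langle\big(X_0f+du(v^\perp)f_\psi\big)^2-(1-\Delta u)f^2\Big\rangle\,dA_0 .\tag{2}$$

Put $s=\sin r$, $c=\cos r$, $q=|\sin\psi|$, and
$$h=\frac1{1+sq},\qquad\varphi=ch .$$
The function $s\sin\psi=g_0(v,\partial_\theta)$ is smooth on the whole unit tangent bundle. By Clairaut's relation it is constant along $g_0$-geodesics. Hence $\varphi$ is Lipschitz, vanishes over $\partial H$, and satisfies
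$$X_0\varphi=-sh\cos\psi .\tag{3}$$
We will apply Lemma 1 to
$$f=e^{u/2}\varphi=\frac{e^{u/2}\cos r}{1+\sin r\,|\sin\psi|}.\tag{4}$$

### 2.3. Fiber integrals

Define the following smooth functions of $r\in[0,\pi/2]$, where a prime denotes $d/dr$:
$$M=\langle h^2\rangle,\qquad N=\langle h^2\cos^2\psi\rangle,\qquad w=\langle\varphi^2\rangle=c^2M,$$
$$P=s^2N-w,\qquad Z=sc\,(M-3N)-w' .$$

**Lemma 2.**

*(i) The function $sZ$ vanishes at $r=0$ and $r=\pi/2$, and $sP-(sZ)'=4\pi s-8$.*

*(ii) We have $\frac34M-\langle h_\psi^2\rangle\ge\frac13$.*

*Proof.* For $0\le\psi\le\pi$ we have $\partial_\psi(-h\cos\psi)=h^2(q+s)$. Since $h$ and $q$ are even in $\psi$, this gives
$$\langle h^2(q+s)\rangle=4 .\tag{5}$$

(i) We use the algebraic identities
$$s^2\cos^2\psi-c^2=2s(q+s)-(1+sq)^2,\qquad c^2=(1+sq)-s(q+s).$$
Multiplying them by $h^2$, integrating, and using (5), we get
$$P=8s-2\pi,\qquad w=\langle h\rangle-4s .$$
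Now $h'=-cqh^2$, and $\langle qh^2\rangle=4-sM$ by (5). Therefore
$$w'=c(sM-8),\qquad (cw)'=-sc^2M+c^2(sM-8)=-8c^2 .$$
It follows that $Z=c(8-3sN)$, so $sZ$ vanishes at both endpoints. Since $s^2N=w+P=w+8s-2\pi$, we have
$$sZ=6\pi c-16sc-3cw .$$
Hence
$$(sZ)'=-6\pi s-16(c^2-s^2)+24c^2=8+8s^2-6\pi s .$$
Subtracting this from $sP=8s^2-2\pi s$ gives $4\pi s-8$.

(ii) Since $q+s\le2$, (5) gives $M\ge2$. Also $h_\psi^2=h^4s^2\cos^2\psi\le h^4s|\cos\psi|$ almost everywhere, so
$$\langle h_\psi^2\rangle\le4\int_0^{\pi/2}\frac{s\cos\psi\,d\psi}{(1+s\sin\psi)^4}=\frac43\Big(1-\frac1{(1+s)^3}\Big)\le\frac76 .$$
Finally, $\frac32-\frac76=\frac13$. ∎

### 2.4. Conclusion

Set
$$Y=\tfrac12\varphi\,du(v)+\varphi_\psi\,du(v^\perp).$$
For the function (4) we have $X_0f+du(v^\perp)f_\psi=e^{u/2}(X_0\varphi+Y)$.

The function $w$ is Lipschitz on $H$ and vanishes on $\partial H$. Integration by parts gives
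$$\int_He^uw\,\Delta u\,dA_0=-\int_He^u\big(w|\nabla u|^2+w'u_r\big)\,dA_0 .$$
By (3), $\langle(X_0\varphi)^2\rangle-w=P$. Thus (2) becomes
$$I(f)=\int_He^u\Big(P+2\langle YX_0\varphi\rangle-w'u_r+\langle Y^2\rangle-w|\nabla u|^2\Big)\,dA_0 .\tag{6}$$

*Terms linear in $du$.* In $YX_0\varphi$, the coefficient of $du(e_2)$ is odd in $\psi$, so it integrates to zero. Integrating the remaining part by parts in $\psi$, we find
$$
\begin{aligned}
2\langle YX_0\varphi\rangle&=-sc\,u_r\,\big\langle h^2\cos^2\psi-(h^2)_\psi\sin\psi\cos\psi\big\rangle\\
&=-sc\,u_r\,\big\langle h^2(\cos^2\psi+\cos2\psi)\big\rangle\\
&=sc\,(M-3N)\,u_r .
\end{aligned}
$$
So the linear terms in (6) add up to $Zu_r$.

*Terms quadratic in $du$.* By Cauchy–Schwarz, $Y^2\le c^2\big(\frac14h^2+h_\psi^2\big)|\nabla u|^2$. Lemma 2(ii) then gives
$$\langle Y^2\rangle-w|\nabla u|^2\le-\tfrac13c^2|\nabla u|^2 .$$

Put $\mathcal E=\int_He^u\cos^2r\,|\nabla u|^2\,dA_0$. We apply Lemma 1, use $dA_0=s\,dr\,d\theta$, and integrate by parts in $r$ with Lemma 2(i):
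$$
\frac{\mathcal E}{3}\le\int_0^{2\pi}\!\!\int_0^{\pi/2}\big(sP\,e^u+sZ\,\partial_r(e^u)\big)\,dr\,d\theta
=4\pi\int_He^u\,dA_0-8\int_0^{2\pi}\!\!\int_0^{\pi/2}e^u\,dr\,d\theta .
$$

Each meridian joins $O$ to $\partial D$, so its $g$-length $\int_0^{\pi/2}e^u\,dr$ is at least $R$. The last double integral is therefore at least $2\pi R$. Dividing by $4\pi$ and applying Cauchy–Schwarz, we obtain
$$\sqrt{2\pi\operatorname{area}(D)}\ \ge\ \int_He^u\,dA_0\ \ge\ 4R+\frac1{12\pi}\int_He^u\cos^2r\,|\nabla u|^2\,dA_0 .\tag{7}$$

This proves $\operatorname{area}(D)\ge8R^2/\pi$. If equality holds, then $u$ is constant, so $D$ is a round hemisphere with pole $O$. Conversely, the hemisphere satisfies the hypothesis and gives equality. ∎

## 3. Proof of the Corollary

Let $R\le\frac12\operatorname{inj}(\Sigma)$. The closed ball $D$ of radius $R$ about $p$ is a smooth disk.

A geodesic segment of length $2R$ is minimizing in $\Sigma$, whereas any two interior points of $D$ are at distance less than $2R$. So every geodesic segment in the interior of $D$ has length less than $2R\le\operatorname{inj}(\Sigma)$, and therefore has no conjugate points. Theorem A gives (1) and its equality case.

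For the eigenvalue bound we follow [C3]. Let $\lambda_1$ be the first Dirichlet eigenvalue of $D$, and let $0=\mu_1<\mu_2\le\mu_3$ be its first Neumann eigenvalues. Croke [C1] proved that $\lambda_1\ge\pi^2/(2R^2)$ for such balls. Hersch [He] proved that every Riemannian disk satisfies
$$\frac1{\lambda_1}+\frac1{\mu_2}+\frac1{\mu_3}\ge\frac{3}{4\pi}\operatorname{area}(D).$$
Together with (1), these give
$$\frac2{\mu_2}\ge\frac{6R^2}{\pi^2}-\frac{2R^2}{\pi^2},$$
that is, $\mu_2\le\pi^2/(2R^2)$. Equality forces equality in (1). ∎

## 4. The lower bounds in Theorem B

We use standard facts from Finsler geometry [BCS]. The *momentum* of a unit vector $v$ is the unique unit covector $\xi$ with $\xi(v)=1$. This defines a diffeomorphism from each unit circle to the unit co-circle. A geodesic segment that remains minimizing after a small prolongation is the only shortest path from its initial to its final point, and these points are not conjugate. Under our hypothesis, this applies to every interior geodesic segment of $D$.

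### 4.1. Polar coordinates

Put
$$\rho(x)=\tfrac12\big(d(O,x)+d(x,O)\big),\qquad\beta(x)=\tfrac12\big(d(O,x)-d(x,O)\big).$$
The set $\Omega=\{\rho<R\}$ lies in the interior of $D$.

If $y$ lies on a shortest path from $O$ to $x$, or from $x$ to $O$, then $\rho(y)\le\rho(x)$ by the triangle inequality. For $x\in\Omega$, these paths are therefore interior geodesics. It follows that $\rho$ and $\beta$ are smooth on $\Omega\setminus\{O\}$. By the first variation formula,
$$\xi_{\rm out}=d\beta+d\rho\qquad\text{and}\qquad\xi_{\rm in}=d\beta-d\rho$$
are the momenta at $x$ of the geodesic from $O$ to $x$ and of the geodesic from $x$ to $O$.

These two covectors are distinct, since otherwise we would obtain a geodesic loop, which cannot be minimizing. If $v$ is the unit vector with momentum $\xi_{\rm out}$, then
$$d\rho(v)=\tfrac12\big(1-\xi_{\rm in}(v)\big)>0 .$$
A geodesic from $O$ cannot remain in $\{\rho\le t\}$, where $t<R$, for time greater than $2t$. So $\rho$ increases from $0$ to $R$ along it.

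Fix a Euclidean structure on $T_OD$, and let $\theta(x)$ be the angle of the initial velocity of the geodesic from $O$ to $x$. By the above,
$$(\rho,\theta):\Omega\setminus\{O\}\to(0,R)\times\mathbb R/2\pi\mathbb Z$$
is a diffeomorphism. For $0<t<R$, the set $D_t=\{\rho\le t\}$ is a disk with smooth boundary $C_t$.

The covector $d\beta$ is the midpoint of the chord $[\xi_{\rm in},\xi_{\rm out}]$ of the strictly convex unit co-disk $B_x^*$. Hence $\widetilde F=F-d\beta$ is positive on nonzero vectors. The chord divides $B_x^*$ into two parts,
$$B_x^\pm=\{\xi\in B_x^*:\ \pm(\xi-d\beta)(\partial_\theta)\ge0\}.$$
Let $|B_x^\pm|$ be their areas in the coordinates $(\xi(\partial_\rho),\xi(\partial_\theta))$, and define
$$a_\pm(t)=\int_0^t\!\!\int_0^{2\pi}|B_x^\pm|\,d\theta\,d\rho,\qquad L_\pm(t)=\int_0^{2\pi}\widetilde F(\pm\partial_\theta)\big|_{\rho=t}\,d\theta .$$
Then $a_+(t)+a_-(t)=\pi\operatorname{area}(D_t)$.

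The set $B_x^\pm$ strictly contains a triangle whose base is the chord, of length $2$, and whose height is $\widetilde F(\pm\partial_\theta)$. Therefore
$$a_\pm'(t)>L_\pm(t).\tag{8}$$

### 4.2. The inequalities in (a)

Fix $x_0\in C_t$. Define $x_{i+1}$ by prolonging the geodesic from $x_i$ to $O$ until it reaches $C_t$. The prolonged geodesic is minimizing. Hence $x_{i+1}\ne x_i$, and each of the two arcs of $C_t$ from $x_i$ to $x_{i+1}$ has $\widetilde F$-length at least
$$d(x_i,O)+d(O,x_{i+1})+\beta(x_i)-\beta(x_{i+1})=2t .$$

Concatenate the positively oriented arcs for $i=0,\dots,n-1$. Suppose that the resulting path makes $\tau$ turns, where $\tau$ is a real number. The negatively oriented arcs then make $n-\tau$ turns. So
$$2tn\le(\tau+1)L_+,\qquad 2tn\le(n-\tau+1)L_- .$$
Consequently $2t\,(1/L_++1/L_-)\le1+2/n$. Letting $n\to\infty$ gives
$$L_++L_-\ge\frac{4}{1/L_++1/L_-}\ge8t .$$
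By (8), $\pi\operatorname{area}(D)>\int_0^R8t\,dt=4R^2$. The second inequality in (a) follows because $2R\ge T$. Optimality is proved in Section 5.

### 4.3. A reverse isoperimetric inequality

Assume now that the geodesics through $O$ are reversible.

**Lemma 3.** *For $0<t<R$ and either sign, the numbers $a=a_\pm(t)$ and $L=L_\pm(t)$ satisfy*
$$L\ge4t,\qquad 4a\ge8tL-L^2 .$$

*Proof.* By symmetry we treat the sign $+$.

We first recall the integral geometry of $D_t$, whose geodesics have bounded length; see [CS, §3], where reversibility is not assumed. Let $\Gamma$ be the space of oriented geodesics of $D_t$ that meet $C_t$ exactly at their two endpoints, and transversely there. Let $\alpha$ be the tautological one-form, and let $\mu$ be the measure on $\Gamma$ induced by $d\alpha$. The remaining geodesics form a null set in the unit cotangent bundle and in every transversal to the flow. The coarea formula therefore gives the following two identities.

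* **Santaló's formula.** For a nonnegative measurable function $G$ of the momentum,
$$\int_\Gamma\Big(\int_\gamma G\Big)\,d\mu=\int_{U^*D_t}G\,|\alpha\wedge d\alpha| .$$
* **The crossing formula.** Let $W$ be an open set of unit covectors along a regular curve $\sigma(\tau)$. The $\mu$-integral of the number of times that the momentum of $\gamma$ lies in $W$ equals $\int_W|d\alpha|$. Since $\alpha=\xi(\sigma')\,d\tau$ on $W$, this is the integral over $\tau$ of the total variation of $\xi\mapsto\xi(\sigma'(\tau))$ on the fiber of $W$.

*Step 1: geodesics turning positively.* By reversibility, the radii at angles $\theta$ and $\theta+\pi$ form a diameter that is geodesic in both directions. In particular, $\xi_{\rm out}$ and $\xi_{\rm in}$ are the momenta of the directions $\partial_\rho$ and $-\partial_\rho$. Let $U_x^+$ be the open arc of the unit co-circle that bounds $B_x^+$. It consists of the momenta of the unit vectors $v$ with $d\theta(v)>0$.

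A geodesic in $\Gamma$ that is not a diameter avoids $O$ and is never tangent to a radius. It meets each diameter at most once, by uniqueness of geodesics between two points. Let $\Gamma^+$ be the set of such geodesics along which $\theta$ increases. For $\gamma\in\Gamma^+$, the angle $\theta$ sweeps out an open arc
$$J(\gamma)=(\theta_0(\gamma),\theta_1(\gamma))\subset\mathbb R/2\pi\mathbb Z$$
of length less than $\pi$.

*Step 2: crossing measures.* On $U_x^+$, the function $\xi(\partial_\rho)$ is monotone, with total variation $(\xi_{\rm out}-\xi_{\rm in})(\partial_\rho)=2$. Applying the crossing formula to a radius gives
$$\mu\{\gamma\in\Gamma^+:\theta\in J(\gamma)\}=2t\qquad\text{for every }\theta .\tag{9}$$

Next let $\sigma$ be a curve with $d\theta(\sigma')>0$. Along $U_x^+$, the function $\xi(\sigma')$ increases from $\xi_{\rm out}(\sigma')$ to $F(\sigma')$, and then decreases to $\xi_{\rm in}(\sigma')$. The two variations are
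$$\widetilde F(\sigma')-d\rho(\sigma')\qquad\text{and}\qquad\widetilde F(\sigma')+d\rho(\sigma').\tag{10}$$
For $\sigma=C_t$ we have $d\rho(\sigma')=0$, and the two subarcs correspond to exiting and entering geodesics. So both $\theta_0$ and $\theta_1$ push $\mu|_{\Gamma^+}$ forward to the same measure
$$m=\widetilde F(\partial_\theta)\big|_{\rho=t}\,d\theta .$$
This measure has no atoms and has total mass $L$.

*Step 3: the area.* Parametrize the unit co-circle at $x$, and let $v$ be the unit vector with momentum $\xi$. Since $\xi(v)=1$ and $\dot\xi(v)=0$, we have
$$\widetilde F(v)\,|\det(\xi,\dot\xi)|=|\det(\xi-d\beta,\dot\xi)| .$$
The integral of the right side over $U_x^+$ is $2|B_x^+|$, because $d\beta$ lies on the chord. In our coordinates, $|\alpha\wedge d\alpha|$ has density $|\det(\xi,\dot\xi)|$. Santaló's formula therefore gives
$$2a=\int_{\Gamma^+}\operatorname{length}_{\widetilde F}(\gamma)\,d\mu(\gamma).$$
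Applying the crossing formula and (10) to $\sigma=\gamma$, we obtain
$$4a=\iint_{\Gamma^+\times\Gamma^+}\#(\gamma\cap\eta)\,d\mu(\gamma)\,d\mu(\eta).\tag{11}$$

*Step 4: inclusion–exclusion.* Consider the following sets of pairs $(\gamma,\eta)\in\Gamma^+\times\Gamma^+$:
$$
\begin{aligned}
E_0&=\{\theta_1(\eta)-\theta_0(\gamma)\in(0,\pi)\bmod2\pi\},\\
E_1&=\{\theta_1(\eta)\in J(\gamma)\},\\
E_2&=\{\theta_0(\gamma)\in J(\eta)\}.
\end{aligned}
$$
The set $E_0$ has measure $L^2/2$, because $m\times m$ is symmetric and $m$ has no atoms. By (9), each of $E_1$ and $E_2$ has measure $2tL$. Both are contained in $E_0$, since the arcs $J$ have length less than $\pi$. Hence $L\ge4t$ and
$$(\mu\times\mu)(E_1\cap E_2)\ge4tL-L^2/2 .$$

If $(\gamma,\eta)\in E_1\cap E_2$, the four points $\theta_0(\eta),\theta_0(\gamma),\theta_1(\eta),\theta_1(\gamma)$ are distinct and occur in this cyclic order. So $\gamma$ and $\eta$ cross, and the swapped pair $(\eta,\gamma)$ is not in $E_1\cap E_2$. Counting both orders in (11) gives $4a\ge8tL-L^2$. ∎

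### 4.4. Proof of (b)

Fix a sign and set $b(t)=a(t)-3t^2$. Lemma 3 says that
$$L\ge4t,\qquad(L-4t)^2\ge4t^2-4b .$$
If $L<6t$, then $2t(L-4t)\ge(L-4t)^2$, and so $L\ge6t-2b/t$. In all cases, (8) therefore gives
$$b'(t)>-\frac2t\max\big(b(t),0\big).\tag{12}$$

We claim that $b>0$ on $(0,R)$. Suppose that $b(t_0)\le0$. Then $b'(t_0)>0$ by (12). Since $b(0)=0$, the function $b$ has a negative minimum at an interior point of $[0,t_0]$. This contradicts (12).

Now (12) shows that $t^2b(t)$ is positive and increasing, so $\lim_{t\to R}b(t)>0$. Adding the results for the two signs gives $\pi\operatorname{area}(D)>6R^2$. ∎

## 5. Optimality in Theorem B(a)

Fix $\lambda\in(0,1)$ and put $\delta=1-\lambda$. On the open square $(-1,1)^2$, define
$$G(a,b)=-\log(1-a^2)-\log(1-b^2),\qquad\Lambda=\{G\le G(\lambda,\lambda)\}.$$
For $\zeta=(p,q)$ with $|p|+|q|<1$, let
$$\Psi_\zeta(a,b)=(a,b)+ab\,\zeta .$$

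**Lemma 4.** *The map $\Psi_\zeta$ embeds $[-1,1]^2$ in the plane. The set $\Psi_\zeta(\Lambda)$ is a convex body of area less than $4$, and its boundary is smooth with positive curvature.*

*Proof.* The Jacobian of $\Psi=\Psi_\zeta$ is $\mathcal J=1+bp+aq$, which is positive on $[-1,1]^2$. Since $\Psi$ is quadratic,
$$\Psi(z)-\Psi(z')=D\Psi\big(\tfrac{z+z'}2\big)(z-z'),$$
so $\Psi$ is injective there. It maps the sides of the square to segments, and its corners to corners of angle less than $\pi$. The image is thus a convex quadrilateral, of area $\iint\mathcal J=4$.

It suffices to show that $G\circ\Psi^{-1}$ has positive definite Hessian in the interior of this quadrilateral. We have
$$\Psi_{aa}=\Psi_{bb}=0,\qquad\Psi_{ab}=\zeta=(p\Psi_a+q\Psi_b)/\mathcal J .$$
By the chain rule, the Hessian in the basis $\Psi_a,\Psi_b$ is
$$\begin{pmatrix}G_{aa}&-\kappa\\-\kappa&G_{bb}\end{pmatrix},\qquad\kappa=\frac{pG_a+qG_b}{\mathcal J}.$$
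Put $\bar a=1-|a|$ and $\bar b=1-|b|$. Then
$$|G_a|\le\frac1{\bar a},\quad|G_b|\le\frac1{\bar b},\quad G_{aa}>\frac1{\bar a^2},\quad G_{bb}>\frac1{\bar b^2},\quad\mathcal J>|p|\bar b+|q|\bar a .$$
Hence $\kappa^2\le(\bar a\bar b)^{-2}<G_{aa}G_{bb}$. ∎

**The metric.** For $z=(x,y)\in\mathbb R^2$, let $\|z\|=\max(|x|,|y|)$. Mollifying $\lambda\|z\|$ and subtracting a constant gives a smooth function $u$ with
$$u(0)=0,\qquad|u_x|+|u_y|\le\lambda,\qquad u(z)\ge\lambda\|z\|-\delta .$$
Define
$$j=\lambda^2u+\lambda\sqrt{(x-y)^2+\delta^2},\qquad f_{a,b}=ax+by+ab\,u+j,$$
and put
$$B_z^*=\{df_{a,b}(z):(a,b)\in\Lambda\}=\Psi_{du(z)}(\Lambda)+dj(z).$$

The covector $-dj$ has the form $-\lambda^2du+\tau\lambda\,(dx-dy)$ with $|\tau|<1$. It therefore lies in the open chord joining $\Psi_{du}(\lambda,-\lambda)$ to $\Psi_{du}(-\lambda,\lambda)$. So $0$ is an interior point of $B_z^*$. By Lemma 4, the bodies $B_z^*$ are the unit co-disks of a smooth, strongly convex Finsler metric on $\mathbb R^2$, namely
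$$F(z,v)=\max_{(a,b)\in\Lambda}df_{a,b}(z)(v).$$

**All geodesics are minimizing.** For $(a,b)\in\partial\Lambda$, the differential $df_{a,b}$ is a unit covector at every point. Consider the unit vector field with this momentum. Along its integral curves, length equals the increase of $f_{a,b}$. Along any other curve, length is at least that increase. These integral curves are therefore minimizing geodesics. Every unit covector at every point has the form $df_{a,b}$ with $(a,b)\in\partial\Lambda$, so every geodesic arises in this way.

**The area of a ball.** Take $(a,b)=\pm(\lambda,\lambda)$ and use $|x+y|+|x-y|=2\|z\|$. This gives
$$d(0,z)\ge\lambda|x+y|+\lambda|x-y|+2\lambda^2u(z)-\lambda\delta\ \ge\ 4\lambda^3\|z\|-3\delta .$$
In particular, the forward balls about $0$ are compact. Since all geodesics are minimizing, $D=\{z:d(0,z)\le1\}$ is a smooth disk satisfying the hypotheses of Theorem B, with $O=0$, $T=1$ and $R\ge\frac12$.

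The disk $D$ lies in a square of side $(1+3\delta)/(2\lambda^3)$, and each co-disk has area less than $4$. Therefore
$$\operatorname{area}(D)\le\frac{(1+3\delta)^2}{\pi\lambda^6}\ \longrightarrow\ \frac1\pi\qquad\text{as }\lambda\to1 .$$
Hence neither constant in Theorem B(a) can be increased. ∎

## References

[B] M. Berger, *Some relations between volume, injectivity radius, and convexity radius in Riemannian manifolds*, in Differential Geometry and Relativity, Reidel, 1976, 33–42.

[BCS] D. Bao, S.-S. Chern, Z. Shen, *An Introduction to Riemann–Finsler Geometry*, Springer, 2000.

[BE] V. Bangert, P. Emmerich, *Area growth and rigidity of surfaces without conjugate points*, J. Differential Geom. 94 (2013), 367–385.

[C1] C. Croke, *Some isoperimetric inequalities and eigenvalue estimates*, Ann. Sci. École Norm. Sup. 13 (1980), 419–435.

[C2] C. Croke, *Curvature free volume estimates*, Invent. Math. 76 (1984), 515–521.

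[C3] C. Croke, *Area of small disks*, Bull. London Math. Soc. 41 (2009), 701–708.

[CCLW] G. Chambers, C. Croke, Y. Liokumovich, H. Wen, *Area of convex disks*, arXiv:1701.06594.

[CK] C. Croke, M. Katz, *Universal volume bounds in Riemannian manifolds*, Surveys in Differential Geometry VIII (2003); arXiv:math/0302248.

[CS] M. Cossarini, S. Sabourau, *Minimal area of Finsler disks with minimizing geodesics*, J. Eur. Math. Soc. 26 (2024), 985–1029.

[G] L. Green, *Auf Wiedersehensflächen*, Ann. of Math. 78 (1963), 289–299.

[He] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris Sér. A-B 270 (1970), A1645–A1648.

[Ho] E. Hopf, *Closed surfaces without conjugate points*, Proc. Nat. Acad. Sci. USA 34 (1948), 47–51.

[I] S. Ivanov, *Filling minimality of Finslerian 2-discs*, Proc. Steklov Inst. Math. 273 (2011), 176–190.

[YZ] L. Yuan, W. Zhao, *Some formulas of Santaló type in Finsler geometry and its applications*, arXiv:1404.5693.
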